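\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{teo}[equation]{Theorem}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{lema}[equation]{Lemma}
\newtheorem{propo}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Rn}{{\mathbb R^n}}
\newcommand{\VV}{\mathbb V}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Dispersive estimates for many-body potentials]{Dispersive estimates for Schr\"odinger operators with many-body potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J10, 81U10 (primary), 35Q41, 42B15, 42B30 (secondary)}

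\begin{abstract}
Let $L=-\Delta+V_1+\dots+V_d$ on $\Rn$, where each $V_j$ is a real function on a subspace of dimension at least three, with symbol-type decay faster than $|x|^{-2}$ and at worst a Coulomb singularity. This class contains $N$-body Hamiltonians with pair interactions of arbitrary strength. We prove that $\|e^{-itL}\|_{L^1\to L^\infty}\leq C|t|^{-n/2}$ if and only if $L\geq-\theta\Delta$ for some $\theta>0$. In particular the estimate holds whenever all $V_j$ are nonnegative. In that case we identify the leading term of $e^{-itL}$ by means of the harmonic function that describes the Hardy space $H^1_L$. Strichartz estimates and a H\"ormander multiplier theorem on $H^1_L$ follow.
\end{abstract}

\maketitle

\begin{flushleft}
{\small {\it Keywords:} Schr\"odinger operator, $N$-body problem, dispersive estimate, Wiener algebra, Hardy space.}
\end{flushleft}

\section{Introduction and main results}

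The subject of this paper is the unitary group $e^{-itL}$ generated by
$$Lf(x)=-\Delta f(x)+V(x)f(x),\qquad x\in\Rn.$$
Our standing hypotheses on the potential are as follows.
\begin{enumerate}
\item[$(A_1)$] $V=V_1+\dots+V_d$, and the functions $V_j$ are real.
\item[$(A_2)$] $V_j(x)=V_j(\Pi_jx)$, where $\Pi_j$ is the orthogonal projection onto a subspace $\VV_j\subseteq\Rn$ of dimension $n_j\geq3$.
\item[$(A_3)$] $V_j\in C^\infty(\VV_j\setminus\{0\})$ and, for some $\kappa>0$,
$$|\partial^\alpha V_j(x)|\leq C|x|^{-1-|\alpha|}(1+|x|)^{-1-\kappa},\qquad x\in\VV_j\setminus\{0\},\quad|\alpha|\leq n_j.$$
\end{enumerate}
By Hardy's inequality $L$ is self-adjoint on $W^{2,2}(\Rn)$. The main example, after a linear change of variables, is the Hamiltonian
$$-\sum_{a=1}^N\frac1{2m_a}\Delta_{x_a}+\sum_{a<b}v_{ab}(x_a-x_b)$$
of $N$ particles in a space of dimension at least three. The $v_{ab}$ may be Schwartz functions or Yukawa potentials $ge^{-|x|}/|x|$.

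Dziuba\'nski and Preisner \cite{DP} showed that for nonnegative potentials of the form $(A_1)$--$(A_2)$ the heat semigroup of $L$ gives the same Hardy space as that of $-\Delta$, up to an explicit isomorphism. Their comparison rests on inverting $I+V(-\Delta)^{-1}$ on $L^1$, which is a statement about zero energy. We make the comparison at all energies and obtain the following result.

\begin{teo}\label{tw1}
Under $(A_1)$--$(A_3)$ the following conditions are equivalent.
\begin{enumerate}[(a)]
\item There is $\theta>0$ such that $L\geq-\theta\Delta$ in the sense of quadratic forms.
\item There is $C>0$ such that
$$\|e^{-itL}f\|_{L^\infty(\Rn)}\leq C|t|^{-n/2}\|f\|_{L^1(\Rn)},\qquad t\neq0,\quad f\in L^1\cap L^2.$$
\end{enumerate}
In particular, (b) holds whenever all $V_j$ are nonnegative.
\end{teo}

There is no restriction on the size of the $V_j$, on their number, or on the relative position of the subspaces. The theorem of Keel and Tao \cite{KT} turns (b) into the full range of Strichartz estimates.

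\begin{coro}
If (a) holds, $2\leq q\leq\infty$ and $2/q+n/r=n/2$, then
$$\|e^{-itL}f\|_{L^q(\RR;L^r(\Rn))}\leq C\|f\|_{L^2(\Rn)}.$$
\end{coro}

Suppose now that all $V_j$ are nonnegative. Then $V_j\in L^r(\VV_j)$ for $r$ near $n_j/2$, so the results of \cite{DP} apply. Let $H^1_L$ be the space of $f\in L^1$ with $\sup_{t>0}|e^{-tL}f|\in L^1$, and put
$$\w(x)=\lim_{t\to\infty}e^{-tL}\mathbf 1(x).$$
It is proved in \cite{DP} that $0<c\leq\w\leq1$ and that $f\mapsto\w f$ is an isomorphism of $H^1_L$ onto the classical Hardy space. The same function governs the unitary group.

\begin{teo}\label{tw2}
If all $V_j$ are nonnegative, then for $f,g\in L^1(\Rn)$
$$\lim_{t\to+\infty}(4\pi it)^{n/2}\int_\Rn g\,e^{-itL}f\,dx=\int_\Rn\w f\,dx\int_\Rn\w g\,dx.$$
\end{teo}

Thus the rate in (b) is attained. The leading term vanishes exactly when $\int\w f=0$, which is the cancellation condition for the atoms of $H^1_L$. Theorem \ref{tw1} also gives H\"ormander's multiplier theorem for $L$ under the classical hypothesis.

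\begin{coro}\label{mult}
Let all $V_j$ be nonnegative, $0\neq\eta\in C_c^\infty(0,\infty)$ and $s>n/2$. If $m$ is a bounded Borel function with $\sup_{t>0}\|\eta\,m(t\,\cdot)\|_{W^{s,2}(\RR)}<\infty$, then $m(L)$ is bounded on $H^1_L$, of weak type $(1,1)$, and bounded on $L^p$ for $1<p<\infty$.
\end{coro}

For one potential decaying in all directions, dispersive estimates go back to Journ\'e, Soffer and Sogge \cite{JSS}; see also \cite{Ya}, \cite{RS}, \cite{BG}. Some smoothness is necessary in dimensions above three \cite{GV}, so the integrability assumptions of \cite{DP} would not suffice here. For many-body potentials the $L^2$ scattering theory is well developed; see \cite{IO} for weak coupling, \cite{SS} for the general case, and the survey \cite{HS}. The closest result known to us is due to Hong \cite{Ho}, who proved Strichartz estimates for small pair interactions. We know of no earlier global $L^1\to L^\infty$ estimate for three or more pairwise interacting particles. Systems with bound clusters violate (a), and we prove no substitute estimate for them.

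The proof uses a norm that tests a function against all convex quadratic phases. The free group contracts this norm, and each $V_j$ produces integrable decay in it, although $V_j$ is constant in some directions. The corresponding device with linear phases is used in \cite{JSS} for short times. We combine this norm with the cluster expansion of Weinberg \cite{We} and van Winter \cite{vW}, and with a Wiener lemma in the time variable, in the manner of Beceanu and Goldberg \cite{BG}.

\section{Auxiliary lemmas}

Let $\cV$ be the family of all sums of the spaces $\VV_j$, including $\{0\}$. For $\VV\in\cV$ or $\VV=\Rn$ set
$$J(\VV)=\{j:\VV_j\subseteq\VV\},\qquad V_\VV=\sum_{j\in J(\VV)}V_j,\qquad L_\VV=-\Delta_\VV+V_\VV\ \text{ on }L^2(\VV),$$
with $L_{\{0\}}=0$. Every nonzero $\VV\in\cV$ has dimension at least three.

By $(A_3)$, Hardy's inequality and Rellich's theorem, multiplication by any of $V_j$, $x\cdot\nabla V_j$, $(x\cdot\nabla)^2V_j$ is compact from $W^{2,2}(\VV_j)$ to $L^2(\VV_j)$. For such potentials and $\{0\}\neq\VV\in\cV$ we quote two results. The first is the HVZ theorem (see \cite{HS}):
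\begin{equation}\label{hvz}
\inf\sigma_{\rm ess}(L_\VV)=\min\{\inf\sigma(L_{\VV'}):\VV'\in\cV,\ \VV'\subsetneq\VV\}.
\end{equation}
The second is the limiting absorption principle at positive energies:
\begin{equation}\label{lap}
\sup_{\e>0}\big\|(1+|x|)^{-1}(L_\VV-\lambda-i\e)^{-1}(1+|x|)^{-1}\big\|_{L^2\to L^2}<\infty,\qquad\lambda>0.
\end{equation}
Mourre theory gives this bound when $\lambda$ is neither an eigenvalue nor a threshold \cite{Mo}, \cite{PSS}, \cite{FH1}, and there are no positive eigenvalues or thresholds by \cite{FH2}.

We shall use the following condition.
\begin{enumerate}
\item[$(R)$] For every nonzero $\VV\in\cV$, every $\lambda\in\RR$, and all compactly supported $f,g\in L^2(\VV)$,
$$\sup_{\e>0}|\langle(L_\VV-\lambda-i\e)^{-1}f,g\rangle|<\infty.$$
\end{enumerate}

\begin{lema}\label{sub}
Each of the conditions (a) and (b) of Theorem \ref{tw1} implies $(R)$. Moreover, (b) implies $L\geq0$.
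\end{lema}
\begin{proof}
Fix a nonzero $\VV\in\cV$ and choose $y\in\VV^\perp$ with $\Pi_jy\neq0$ for all $j\notin J(\VV)$. Conjugate $L$ with the translation by $ry$ and let $r\to\infty$. The resulting operators converge to $L_\VV-\Delta_{\VV^\perp}$ on the core $C_c^\infty(\Rn)$, so the unitary groups converge strongly. Hence $L_\VV-\Delta_{\VV^\perp}$ inherits (a) or (b) from $L$.

Assume (a). Testing on products whose second factor is spread out, we get $L_\VV\geq-\theta\Delta_\VV$. For $\lambda\leq0$ the spectral theorem gives
$$|\langle(L_\VV-\lambda-i\e)^{-1}f,g\rangle|\leq\theta^{-1}\|(-\Delta_\VV)^{-1/2}f\|_2\,\|(-\Delta_\VV)^{-1/2}g\|_2,$$
and the right side is finite because $\dim\VV\geq3$. For $\lambda>0$ we use \eqref{lap}.

Assume (b). Factoring out the free group on $\VV^\perp$, we get
$$\|e^{-itL_\VV}\|_{L^1\to L^\infty}\leq C|t|^{-\dim\VV/2}.$$
So $\langle e^{-itL_\VV}f,g\rangle$ is integrable in $t$, which yields $(R)$. Also $e^{-itL_\VV}\to0$ weakly, so $L_\VV$ has no eigenvalues. By \eqref{hvz} and induction, $L_\VV\geq0$ for all $\VV\in\cV$. The largest $\VV$ gives $L\geq0$.
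\end{proof}

We now introduce the norm. Let $E=\Rn\times\Rn$ and identify $\Rn$ with the first factor. The second factor will carry the second variable of the kernel of $e^{-itL}$. An operator on functions on a subspace of $E$ acts on functions on $E$ with the orthogonal variables frozen. Let $\cQ$ be the set of real convex polynomials on $E$ of degree at most two, and let $Y$ be the completion of the Schwartz class $\cS(E)$ in the norm
$$\|f\|_Y=\sup_{q\in\cQ}\Big|\int_Ef\,e^{iq}\Big|.$$
Since $\|f\|_Y\leq\|f\|_{L^1(E)}$, the space $Y$ is separable. The norm of an operator on $Y$ is denoted by $\|\cdot\|$.

Fix $0\leq\varphi\in C_c^\infty(0,\infty)$ with $\sum_{l\in\mathbb Z}\varphi(2^{-l}r)=1$ for $r>0$, and put
$$V_{j,l}(x)=\varphi(2^{-l}|\Pi_jx|)V_j(x),\qquad a_l=2^{-l}(1+2^l)^{-1-\kappa}.$$

\begin{lema}\label{free}
Let $\VV$ be a subspace of $\Rn$ and $t\geq0$.
\begin{enumerate}[(i)]
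\item $\|e^{it\Delta_\VV}\|\leq1$.
\item If $\VV_j\subseteq\VV$, then $\|V_{j,l}\,e^{it\Delta_\VV}\|\leq C_0a_l(1+4^{-l}t)^{-3/2}$.
\item If an operator $T$ has a kernel in $\cS(\VV\times\VV)$, then $\|T\|$ is bounded by a fixed Schwartz seminorm of that kernel.
\end{enumerate}
\end{lema}
\begin{proof}
Write points of $E$ as $(x,y)$ with $x\in\VV$ and $y\in E\ominus\VV$. Let $q\in\cQ$, let $M\geq0$ be its Hessian in $x$, and let $t>0$. Evaluating a Fresnel integral, we find
\begin{equation}\label{fres}
\begin{gathered}
e^{it\Delta_\VV}e^{iq}=\det(I+2tM)^{-1/2}e^{iq_t},\\
q_t(x,y)=\min_{x'\in\VV}\Big(q(x',y)+\frac{|x-x'|^2}{4t}\Big).
\end{gathered}
\end{equation}
Partial minimization preserves convexity, so $q_t\in\cQ$. The operator $e^{it\Delta_\VV}$ is its own transpose, and (i) follows.

On $\VV_j$ the function $V_{j,l}(2^lx)e^{-i|x|^2/2}$ is supported in a fixed annulus, and its derivatives up to order $n_j$ are bounded by $Ca_l$. Its Fourier transform therefore has $L^1$ norm at most $Ca_l$. Thus
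$$V_{j,l}(x)=\int_{\VV_j}g(\xi)\exp\Big(\frac i2\,4^{-l}|\Pi_jx|^2+i2^{-l}\xi\cdot x\Big)d\xi,\qquad\|g\|_1\leq Ca_l.$$
So $V_{j,l}e^{iq}$ is a superposition, of total mass at most $Ca_l$, of functions $e^{i\wt q}$ with $\wt q\in\cQ$ whose Hessian in $x$ is $M+4^{-l}\Pi_j$. Since
$$\det\big(I+2t(M+4^{-l}\Pi_j)\big)\geq(1+4^{-l}t)^{n_j},$$
we obtain (ii) from \eqref{fres} by transposition.

For (iii) write $T(x,x')=\int\wt T(x,\xi)e^{i\xi\cdot x'}d\xi$. For fixed $x$ and $\xi$ the function $(x',y)\mapsto\xi\cdot x'+q(x,y)$ belongs to $\cQ$. Hence $\|T\|\leq\|\wt T\|_{L^1(\VV\times\VV)}$.
\end{proof}

Let $\fA$ consist of the kernels $T=c\delta+T^\circ(t)$ on $\RR$, where $\delta$ is the unit mass at the origin, $c\in\mathbb C$, $T^\circ$ is a strongly measurable family of operators on $Y$, and
$$\|T\|_\fA=|c|+\int_\RR\|T^\circ(t)\|\,dt<\infty.$$
With convolution, the integrals being taken on each vector, $\fA$ is a Banach algebra with unit $\delta$. Let $\fA_+$ be the closed subalgebra of kernels supported in $[0,\infty)$. For a kernel $T$ with such support we write $T_\e=e^{-\e t}T$; this operation respects convolution. For $T\in\fA_+$ the transform
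$$\wh T(z)=cI+\int_0^\infty e^{izt}T^\circ(t)\,dt$$
is multiplicative, norm continuous for $\Im z\geq0$, and holomorphic for $\Im z>0$.

For $j\in J(\VV)$ and $t>0$ put
$$G_j^\VV(t)=-i\sum_{l\in\mathbb Z}V_{j,l}\,e^{it\Delta_\VV},\qquad G^\VV=\sum_{j\in J(\VV)}G_j^\VV.$$
By Lemma \ref{free},
\begin{equation}\label{gamma}
\|G_j^\VV(t)\|\leq\gamma(t):=C_0\sum_la_l(1+4^{-l}t)^{-3/2},\qquad\int_0^\infty\gamma=2C_0\sum_l4^la_l<\infty.
\end{equation}
Thus $G_j^\VV\in\fA_+$. A superscript $[\nu]$ will mean that every $V_j$ is replaced by $\sum_{|l|\leq\nu}V_{j,l}\in C_c^\infty(\VV_j)$. The bound \eqref{gamma} persists after this replacement, and $G_j^{\VV,[\nu]}\to G_j^\VV$ in $\fA_+$ as $\nu\to\infty$.

For a word $w=j_1\dots j_k$ in the alphabet $J(\VV)$ let
$$G_w^\VV=G_{j_1}^\VV*\dots*G_{j_k}^\VV,\qquad[w]=\VV_{j_1}+\dots+\VV_{j_k}.$$
The empty word gives $\delta$ and $\{0\}$. Fix $\beta>0$ with $d\int_0^\infty e^{-\beta t}\gamma(t)\,dt\leq1/2$. Then the series
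$$S^\VV=\sum_wG_w^\VV$$
converges absolutely in the norm $\|T_\beta\|_\fA$, and $S^\VV$ is the convolution inverse of $\delta-G^\VV$. All sums over words below are understood in this sense. If $\VV'\subseteq\VV$ and $w$ is a nonempty word in $J(\VV')$, then
\begin{equation}\label{spect}
G_w^\VV(t)=G_w^{\VV'}(t)\,e^{it\Delta_{\VV\ominus\VV'}},
\end{equation}
because the last factor commutes with all the operators involved.

Fix a nonzero $\VV\in\cV$. For $\phi,\psi\in C_c^\infty(\VV)$ let $\Theta_{\psi,\phi}$ be the operator with kernel $\psi(x)\phi(x')$, and let $\cK$ be the closed linear span of these operators on $Y$. By Lemma \ref{free}(iii), $\cK$ contains every operator with a kernel in $\cS(\VV\times\VV)$. The Bochner space $L^1(\RR_+;\cK)$ is a closed subspace of $\fA_+$. Finite sums of kernels $h(t)\Theta_{\psi,\phi}$, with $h\in L^1(\RR_+)$, are dense in it.

\begin{lema}\label{words}
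If $w=w'w''$ and $[w']=[w'']=\VV$, then $G_w^\VV\in L^1(\RR_+;\cK)$.
\end{lema}
\begin{proof}
By approximation we may assume that $V_j\in C_c^\infty(\VV_j)$. Let $w=j_1\dots j_k$ and
$$T(s)=V_{j_1}e^{is_1\Delta_\VV}\cdots V_{j_k}e^{is_k\Delta_\VV},\qquad s\in\RR_+^k.$$
Up to a constant factor, $G_w^\VV(t)$ is the integral of $T(s)$ over $s_1+\dots+s_k=t$. Also $\|T(s)\|\leq\prod_m\gamma(s_m)$. By Fubini's theorem it suffices to show that $T$ is a continuous $\cK$-valued function on an open set of full measure.

We work on $L^2(\VV)$. With $p=-i\nabla$ and $\tau_m=s_m+\dots+s_k$,
$$T(s)=e^{i\tau_1\Delta_\VV}V_{j_1}(\Lambda_1)\cdots V_{j_k}(\Lambda_k),\qquad\Lambda_m=\Pi_{j_m}(x+2\tau_mp).$$
Let $O$ be the set of $s$ for which the components of $\Lambda_1,\dots,\Lambda_k$ span all linear forms in $(x,p)$. Its complement is the zero set of the polynomial
$$\det\sum_{m=1}^k\begin{pmatrix}\Pi_{j_m}&2\tau_m\Pi_{j_m}\\2\tau_m\Pi_{j_m}&4\tau_m^2\Pi_{j_m}\end{pmatrix},$$
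where the matrix acts on $\VV\times\VV$. This polynomial is nonzero at the point where $\tau_m=1$ for the letters of $w'$ and $\tau_m=0$ for those of $w''$, because each of the two words spans $\VV$. Hence $O$ is open and has full measure.

Let $s\in O$, and let $\mathcal I$ be the span of the products $g_1(\Lambda_1)\cdots g_k(\Lambda_k)$ with $g_m\in\cS(\VV_{j_m})$. These operators are bounded on $L^2(\VV)$. The commutator of a linear form in $(x,p)$ with $g_m(\Lambda_m)$ is again a Schwartz function of $\Lambda_m$. So is the product of $g_m(\Lambda_m)$ with a component of $\Lambda_m$. A component of $\Lambda_m$ can therefore be commuted to the $m$-th factor and absorbed there. Since these components span, $\mathcal I$ is invariant under left and right multiplication by every linear form.

Conjugation by $e^{i\tau_1\Delta_\VV}$ preserves linear forms. It follows that
$$(|x|^2+|p|^2)^r\,T(s)\,(|x|^2+|p|^2)^r$$
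is bounded on $L^2(\VV)$ for every $r\in\mathbb N$, locally uniformly in $s\in O$. Thus the kernel of $T(s)$ is locally bounded in $\cS(\VV\times\VV)$. It is continuous in $s$ as a distribution, and hence continuous in $\cS(\VV\times\VV)$. Lemma \ref{free}(iii) completes the proof.
\end{proof}

\section{Proof of Theorem \ref{tw1}}

The main step is to remove the exponential weight from $S^\VV$.

\begin{propo}\label{main}
If $(R)$ holds, then $S^\VV\in\fA_+$ for every $\VV\in\cV$ and for $\VV=\Rn$.
\end{propo}

By \eqref{spect} and Lemma \ref{free}(i), the case $\VV=\Rn$ follows from that of the largest element of $\cV$. For $\VV\in\cV$ we use induction on the dimension, starting from $S^{\{0\}}=\delta$. Fix $\VV\neq\{0\}$ and assume the assertion for all $\VV'\in\cV$ with $\VV'\subsetneq\VV$. We drop the superscript $\VV$ and put $A=\delta-G$. The inductive step consists of the next three lemmas.

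\begin{lema}\label{cluster}
There are $B,B'\in\fA_+$ and $N,N'\in L^1(\RR_+;\cK)$ such that
\begin{equation}\label{param}
B*A=\delta-N,\qquad A*B'=\delta-N'.
\end{equation}
\end{lema}
\begin{proof}
For $\VV'\in\cV$ with $\VV'\subsetneq\VV$ let $C_{\VV'}=\sum_{[w]=\VV'}G_w$. The sum $\sum_{[w]\subseteq\VV'}G_w$ belongs to $\fA_+$ by the inductive hypothesis and \eqref{spect}. Subtracting the contributions of smaller subspaces, we see successively that every $C_{\VV'}$ belongs to $\fA_+$. Hence so do
$$D=\sum_{\VV'\subsetneq\VV}C_{\VV'},\qquad Z=\sum_{\VV'\subsetneq\VV}\ \sum_{j:\,\VV'+\VV_j=\VV}C_{\VV'}*G_j,$$
and the kernel $Z'$ defined like $Z$ with $G_j*C_{\VV'}$ in place of $C_{\VV'}*G_j$.

A word that spans $\VV$ has a unique shortest initial segment that spans $\VV$, and a unique shortest final segment that does so. Therefore
$$S=D+Z*S=D+S*Z'.$$
Put $N=Z*Z$, $N'=Z'*Z'$, $B=D+Z*D$ and $B'=D+D*Z'$. Iterating once gives $S=B+N*S=B'+S*N'$, and convolution with $A$ gives \eqref{param}.

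The kernel $N$ is a sum over words of the type considered in Lemma \ref{words}. On a bounded interval $[0,T]$ this sum converges in the unweighted norm, so $\mathbf 1_{[0,T]}N\in L^1(\RR_+;\cK)$. Since $N\in\fA_+$, we may let $T\to\infty$. The same argument applies to $N'$.
\end{proof}

\begin{lema}\label{invert}
The operator $\wh A(z)$ is invertible on $Y$ whenever $\Im z\geq0$, and
$$M:=\sup_{\Im z\geq0}\|\wh A(z)^{-1}\|<\infty.$$
\end{lema}
\begin{proof}
By the Riemann--Lebesgue lemma, $\|\wh N(z)\|$ and $\|\wh{N'}(z)\|$ are at most $1/2$ for large $|z|$. For such $z$, \eqref{param} shows that $\wh A(z)$ is invertible and $\|\wh A(z)^{-1}\|\leq2\|B\|_\fA$. By continuity and compactness it remains only to prove invertibility at every point.

Wherever $F(z)=\wh A(z)^{-1}$ exists, \eqref{param} gives $F=\wh B+\wh NF=\wh{B'}+F\wh{N'}$, and so
$$F=\wh B+\wh N\wh{B'}+\wh NF\wh{N'}.$$
Choose finite sums $N_0$, $N_0'$ of kernels $h(t)\Theta_{\psi,\phi}$ such that
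$$\|N-N_0\|_\fA\|N'\|_\fA+\|N_0\|_\fA\|N'-N_0'\|_\fA\leq1/2.$$
Then
\begin{equation}\label{absorb}
\|F(z)\|\leq2\|B\|_\fA+2\|N\|_\fA\|B'\|_\fA+2\|\wh{N_0}(z)F(z)\wh{N_0'}(z)\|.
\end{equation}

Fix $\lambda\in\RR$. Let $\e_0\geq0$ be the least number such that $F(\lambda+i\e)$ exists for all $\e>\e_0$. We claim that for $z=\lambda+i\e$ with $\e>\e_0$,
\begin{equation}\label{scalar}
\begin{gathered}
\Theta_{\psi,\phi}F(z)\Theta_{\psi',\phi'}=s(z)\Theta_{\psi,\phi'},\\
s(z)=\int_\VV\phi\psi'-\int_\VV V_\VV\phi\cdot(L_\VV-z)^{-1}\psi'.
\end{gathered}
\end{equation}
On $\cS(E)$ we have $\wh{G^{[\nu]}}(z)=-V_\VV^{[\nu]}(-\Delta_\VV-z)^{-1}$. If $\e$ is large, these operators have norm at most $1/2$ both on $Y$ and on $L^2(\VV)$, uniformly in $\nu$. They converge to $\wh G(z)$ in norm on $Y$, and strongly to $-V_\VV(-\Delta_\VV-z)^{-1}$ on $L^2(\VV)$. On $L^2(\VV)$,
$$\big(I+V_\VV(-\Delta_\VV-z)^{-1}\big)^{-1}=I-V_\VV(L_\VV-z)^{-1}.$$
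Comparing the two Neumann series term by term gives \eqref{scalar} for large $\e$. Both sides are analytic in $\e>\e_0$, so the claim follows.

The function $V_\VV\phi$ is in $L^2$ and has compact support. By $(R)$, $s(\lambda+i\e)$ is bounded for $\e>0$. Now \eqref{absorb} and \eqref{scalar} show that $\|F(\lambda+i\e)\|$ is bounded for $\e>\e_0$. Hence $\wh A(\lambda+i\e_0)$ is invertible. Invertibility is an open condition, so $\e_0=0$.
\end{proof}

\begin{lema}\label{wiener}
The kernel $S$ belongs to $\fA_+$.
\end{lema}
\begin{proof}
We first find a constant $C_*$ such that
\begin{equation}\label{apriori}
\e\in[0,\beta]\ \text{ and }\ S_\e\in\fA_+\quad\Longrightarrow\quad\|S_\e\|_\fA\leq C_*.
\end{equation}
Take $\chi,\wt\chi\in\cS(\RR)$ such that $\wh\chi$ is supported in $[-1,1]$, $\sum_{l\in\mathbb Z}\wh\chi(\lambda-l)=1$, and the transform of $\wt\chi$ equals $1$ on $[-1,1]$. Fix $\eta>0$ so small that
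$$\int_0^\infty\|\wt\chi(\cdot-\eta s)-\wt\chi\|_{L^1(\RR)}\,\|G(s)\|\,ds\leq\frac1{2M}.$$
Put $\chi_l(t)=\eta\chi(\eta t)e^{-il\eta t}$, and define $\wt\chi_l$ in the same way. Then $\chi_l*\wt\chi_l=\chi_l$. By the choice of $\eta$, the kernel
$$E_l=\wt\chi_l*G_\e-\wt\chi_l\,\wh G(l\eta+i\e)$$
satisfies $\|E_l\|_\fA\leq1/(2M)$. We have
$$\chi_l*A_\e=\chi_l\,\wh A(l\eta+i\e)-\chi_l*E_l.$$
Convolve on the left with $S_\e$ and multiply on the right by $F(l\eta+i\e)$. This gives
$$\chi_l*S_\e=\big(\chi_l+\chi_l*S_\e*E_l\big)F(l\eta+i\e).$$
The term containing $E_l$ has norm at most $\frac12\|\chi_l*S_\e\|_\fA$, so
\begin{equation}\label{piece}
\|\chi_l*S_\e\|_\fA\leq2M\|\chi\|_1.
\end{equation}

The set $\{N_\e:0\leq\e\leq\beta\}$ is compact in $L^1(\RR_+;\cK)$. Hence there is $\rho\in\cS(\RR)$, with $\wh\rho$ of compact support, such that $\|N_\e-\rho*N_\e\|_\fA\leq1/2$ for all these $\e$. For some $l_0$ we have $\rho=\sum_{|l|\leq l_0}\rho*\chi_l$. By \eqref{param},
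$$S_\e=B_\e+(N_\e-\rho*N_\e)*S_\e+\sum_{|l|\leq l_0}N_\e*\rho*\chi_l*S_\e.$$
Together with \eqref{piece} this proves \eqref{apriori}.

We know that $S_\beta\in\fA_+$. Suppose that $\e,\e'\in[0,\beta]$, $S_\e\in\fA_+$ and $\|G_\e-G_{\e'}\|_\fA<1/C_*$. By \eqref{apriori}, $A_{\e'}$ is invertible in $\fA_+$. Its inverse is $S_{\e'}$, as one sees on multiplying by $e^{-(\beta-\e')t}$ and using uniqueness of the inverse of $A_\beta$. The map $\e\mapsto G_\e$ is uniformly continuous on $[0,\beta]$, so we reach $\e=0$ in finitely many steps.
\end{proof}

This proves Proposition \ref{main}. From now on $G=G^\Rn$, $S=S^\Rn$ and $U_0(t)=e^{it\Delta}$.

\begin{lema}\label{disp}
If $S\in\fA_+$, then condition (b) holds.
\end{lema}
\begin{proof}
Since $G^{[\nu]}\to G$ in $\fA_+$, for large $\nu$ we have $S^{[\nu]}\in\fA_+$, and $S^{[\nu]}\to S$ in $\fA_+$. The operators $-\Delta+V^{[\nu]}$ converge to $L$ on the core $C_c^\infty(\Rn)$, so the unitary groups converge strongly. It is therefore enough to prove (b) for $V^{[\nu]}$ and $t>0$, with a constant independent of large $\nu$. We omit $\nu$ from the notation and write $U(t)=e^{-itL}$.

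The potential and all its derivatives are now bounded. The Dyson series for $U(t)$ converges in $\cS(E)$ and gives
\begin{equation}\label{duh}
U(t)=\int_{[0,t]}U_0(t-r)\,dS(r),\qquad dS(r)=\delta+S^\circ(r)\,dr,\qquad S^\circ(r)=-iVU(r).
\end{equation}

For an operator $T$ on $\Rn$, regarded as a distribution on $E$, put
$$\|T\|_*=\sup\{|\langle T,h\rangle|:h\in\cS(E),\ \|h\|_Y\leq1\}.$$
Taking $h=g\otimes f$ shows that $\|T\|_{L^1\to L^\infty}\leq\|T\|_*$. The phase $|x-y|^2/4t$ belongs to $\cQ$, so
\begin{equation}\label{u0}
\|U_0(t)\|_*\leq(4\pi t)^{-n/2}.
\end{equation}
Let $T_1,T_2$ be products of the operators $V$, $U_0(s)$ and $U(s)$, and let $\top$ denote transposition. Then $\langle T_1^\top TT_2,h\rangle=\langle T,(T_1\otimes T_2)h\rangle$. Interchanging the two factors of $E$ is an isometry of $Y$. Hence
\begin{equation}\label{module}
\|T_1^\top TT_2\|_*\leq\|T_1\|\,\|T\|_*\,\|T_2\|.
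\end{equation}
Each of $V$, $U_0(s)$, $U(s)$ is its own transpose.

Put $b(t)=t^{n/2}\|U(t)\|_*$. Up to a unimodular factor, the $m$-th term of the Dyson series is the integral of
$$U_0(s_0)VU_0(s_1)\cdots VU_0(s_m)$$
over $s_0+\dots+s_m=t$. The largest $s_k$ is at least $t/(m+1)$. Apply \eqref{u0} to the factor $U_0(s_k)$, and apply \eqref{module} and \eqref{gamma} to the $m$ remaining factors. By the choice of $\beta$,
\begin{equation}\label{short}
b(t)\leq\sum_{m\geq0}(m+1)^{1+n/2}\,2^{-m}e^{\beta t}=Ce^{\beta t}.
\end{equation}

For large times write $U(t)=U(t/2)U(t/2)$. Use \eqref{duh} for the right factor and split the integral at $r=t/4$. In the first part use the transpose of \eqref{duh} for the left factor. The result is
\begin{equation}\label{split}
\begin{split}
U(t)={}&\int_{[0,t/2]}\int_{[0,t/4]}dS(r')^\top\,U_0(t-r-r')\,dS(r)\\
&+\int_{t/4}^{t/2}U(t/2)\,U_0(t/2-r)\,S^\circ(r)\,dr.
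\end{split}
\end{equation}
In the first term $t-r-r'\geq t/4$, and we estimate $U_0(t-r-r')$ by \eqref{u0}. In the second term we use the norm $\|\cdot\|_*$ on $U(t/2)$, and Lemma \ref{free}(i) on $U_0$. By \eqref{module},
$$b(t)\leq\|S\|_\fA^2+2^{n/2}\,b(t/2)\int_{t/4}^\infty\|S^\circ(r)\|\,dr.$$
Because $S^{[\nu]}$ converges in $\fA_+$, there is $t_0$, independent of large $\nu$, such that $b(t)\leq C+\frac12b(t/2)$ for $t\geq t_0$. Together with \eqref{short} on $(0,t_0]$, this bounds $b$ uniformly.
\end{proof}

If (a) holds, then Lemma \ref{sub}, Proposition \ref{main} and Lemma \ref{disp} give (b).

Conversely, assume (b). By Lemma \ref{sub} and Proposition \ref{main}, $\delta-G$ is invertible in $\fA_+$. So is $\delta-(1+\sigma)G$ for small $\sigma>0$, and its inverse is the kernel $S$ of the potential $(1+\sigma)V$. By Lemma \ref{disp}, the operator $-\Delta+(1+\sigma)V$ satisfies (b). By Lemma \ref{sub} it is nonnegative. This is (a) with $\theta=\sigma/(1+\sigma)$, and the proof of Theorem \ref{tw1} is complete.

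\section{Proofs of Theorem \ref{tw2} and Corollary \ref{mult}}

\begin{proof}[Proof of Theorem \ref{tw2}]
By Theorem \ref{tw1} we may take $f,g\in\cS(\Rn)$. Let $h=g\otimes f$. Pair \eqref{split} with $h$, estimate the second term as before, and let $\nu\to\infty$. For the original potential we obtain, as $t\to\infty$,
$$\int_\Rn g\,e^{-itL}f=\int_{[0,t/2]}\int_{[0,t/4]}\big\langle U_0(t-r-r'),(dS(r')\otimes dS(r))h\big\rangle+o(t^{-n/2}).$$
On the region of integration the functionals $(4\pi it)^{n/2}U_0(t-r-r')$ are uniformly bounded on $Y$. For fixed $r,r'$ they converge on $\cS(E)$, and hence on $Y$, to integration over $E$. By dominated convergence the limit in the theorem equals
\begin{equation}\label{limit}
\int_E\big(\wh S(0)\otimes\wh S(0)\big)h.
\end{equation}

We use two facts from \cite[Sections 2 and 4]{DP}. First, $I+V(-\Delta)^{-1}$ and $I-VL^{-1}$ are bounded and mutually inverse on $L^1(\Rn)$. Second,
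$$\int(I-VL^{-1})f=\int\w f.$$
For $\mu>0$ we have $\wh{G^{[\nu]}}(-\mu)=-V^{[\nu]}(\mu-\Delta)^{-1}$ on $\cS(E)$. Let $\mu\to0$ and $\nu\to\infty$. By dominated convergence, $I-\wh G(0)$ agrees on $L^1(E)$ with $I+V(-\Delta)^{-1}$. Therefore $\wh S(0)$ agrees there with $I-VL^{-1}$, and \eqref{limit} equals $\int\w g\int\w f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
We pass from dispersion to a Plancherel estimate, as in \cite{COSY}. Let $f\in L^1\cap L^2$ and $R>0$, and let $\mu_f$ be the spectral measure of $L$ associated with $f$. The kernel of $e^{-tL}$ is dominated by the Gauss kernel. Together with Theorem \ref{tw1} this gives
$$|\langle e^{-itL}e^{-L/R^2}f,f\rangle|\leq C\min(R^n,|t|^{-n/2})\|f\|_1^2.$$
By Fourier inversion, $e^{-\lambda/R^2}d\mu_f(\lambda)$ has a density bounded by $CR^{n-2}\|f\|_1^2$. Hence, for bounded Borel functions $\Phi$ supported in $[0,R]$,
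$$\|\Phi(\sqrt L)f\|_2^2\leq CR^{n-2}\|f\|_1^2\int_0^{R^2}|\Phi(\sqrt\lambda)|^2d\lambda\leq CR^n\|\Phi(R\,\cdot)\|_2^2\,\|f\|_1^2.$$

For an injective nonnegative self-adjoint operator with Gaussian heat kernel bounds, this inequality implies the multiplier theorem under the $W^{s,2}$ condition with $s>n/2$. The weak type and $L^p$ bounds are in \cite[Theorem 3.1]{DOS}. The bound on the Hardy space defined by the square function is in \cite{KU}. That space coincides with $H^1_L$ by \cite{HLMMY}.
\end{proof}

\end{document}
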